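# Stable minimal hypersurfaces with arbitrarily fast volume growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Complete two-sided stable minimal hypersurfaces in $\mathbb R^{n+1}$ are flat for $n\le 6$. We show that for every $n\ge7$ they obey no volume growth bound at all, even when embedded and diffeomorphic to $\mathbb R^n$. The examples are not proper, so the Colding–Minicozzi properness theorem for embedded minimal disks fails in $\mathbb R^8$. In all sufficiently large dimensions we also construct *properly* embedded stable minimal disks whose area in Euclidean balls grows arbitrarily fast.

## 1. Introduction

A two-sided minimal hypersurface $M^n\subset\mathbb R^{n+1}$ is *stable* if
$$Q(f):=\int_M|\nabla f|^2-|A|^2f^2\ge0\qquad\text{for all }f\in C_c^\infty(M).$$

**Previous results.** Complete stable minimal hypersurfaces are flat for $n\le6$. This is due to do Carmo–Peng, Fischer-Colbrie–Schoen and Pogorelov ($n=2$), Chodosh–Li [CL] ($n=3$), Chodosh–Li–Minter–Stryker [CLMS] ($n=4$), Mazet [Ma] ($n=5$), and Hong–Li–Wang [HLW] ($n=6$). The proofs for $n=4,5$ work by deriving Euclidean volume growth from stability. Area bounds are also the basic hypothesis of the regularity and compactness theory [SSY, SS, Be]; see [Fl] for the equivalence of intrinsic and extrinsic bounds.

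For $n\ge7$ flatness fails [BDG, HS], but the classical counterexamples are area-minimizing and have Euclidean volume growth. This leaves the question of whether stability still controls volume.

The question also arises in do Carmo's problem: is every complete noncompact constant-mean-curvature hypersurface of finite index minimal? Wang [Wa] proves this for $n\le6$, using flatness of stable minimal blow-ups, and points out that this input is lost for $n\ge7$. In all dimensions the answer is yes under subexponential volume growth [INS] or proper embeddedness [Ni].

Rapid area growth is known for proper minimal immersions in $\mathbb R^3$ and for stable surfaces of higher codimension [CMM]. For stable hypersurfaces, the universal cover of a Hardt–Simon leaf diffeomorphic to $S^1\times\mathbb R^{n-1}$ is an immersion with growth $R^{n+1}$. I know of no earlier embedded stable hypersurface with more than Euclidean growth, and of no immersed one with superpolynomial growth.

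Complete embedded minimal disks in $\mathbb R^3$ are proper [CM]. For $n\ge3$, Aryan–McWeeney [AM] constructed complete embedded nonproper minimal hypersurfaces. Theirs have infinite topology and unbounded curvature. See [AMT] for positive results in $\mathbb R^4$.

**New results.** Let $V:(0,\infty)\to(0,\infty)$ be any increasing function.

**Theorem A.** *For every $n\ge7$ there is a complete, embedded, stable minimal hypersurface $M\subset\mathbb R^{n+1}$, diffeomorphic to $\mathbb R^n$ and not proper, whose intrinsic balls satisfy*
$$\operatorname{Vol}B_R^M(o)\ge V(R)\quad\text{for all large }R.$$

By [HLW], the range $n\ge7$ is sharp. In high dimensions, properness does not restore any bound.

**Theorem B.** *There is $n_0$, independent of $V$, such that for every $n\ge n_0$ there is a properly embedded stable minimal hypersurface $M\subset\mathbb R^{n+1}$ with*
$$\operatorname{Area}(M\cap B_R(0))\ge V(R)\quad\text{for all large }R.$$
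*It is diffeomorphic to $\mathbb R^n$, and $M\cap B_R(0)$ is a disk for every $R$.*

After rescaling, this shows that properly embedded stable minimal disks in $B_2$ satisfy no a priori area bound in $B_1$.

**Theorem C.** *For every $n\ge7$ there is a complete, embedded, stable minimal hypersurface in $\mathbb R^{n+1}$, diffeomorphic to $\mathbb R^n$, which has bounded second fundamental form and is not proper.*

We do not compute $n_0$. These theorems do not settle do Carmo's problem for $n\ge7$. They show that no volume bound for stable minimal hypersurfaces can replace flatness there.

**Method.** The examples spiral around the cone over $S^1\times S^{n-2}$. On its universal cover this cone has a continuum of positive Jacobi fields, proportional to $e^{\varepsilon\theta}$, where $\theta$ is the angle on $S^1$. Superposing modes with $\varepsilon\to0$ makes the spiral as tight as we wish. As in [BDG], we then solve a graph equation between explicit barriers. The corrections to the linear modes are modelled on the classical barriers for Fisher–KPP fronts.

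## 2. Graphs in the angular direction

Let $n=k+2$ and $\kappa=1/k$. Write points of $\mathbb R^{n+1}=\mathbb C\times\mathbb R^{k+1}$ as $(\rho e^{i\theta},x)$, with $\theta\in\mathbb R$, and put
$$y=|x|,\qquad u=\rho^2,\qquad t=y^2/k,\qquad s=\log u.$$
The minimal cone over $S^1\times S^k$ is $\{u=t\}$.

A function $\Theta$ on an open subset of $\mathbb B=\{X=(\rho,x):\rho>0\}$ defines an embedded hypersurface $\{(\rho e^{i\Theta},x)\}$, which we call its graph. Its metric is $d\rho^2+|dx|^2+\rho^2d\Theta^2$ and its area element is $W=(1+\rho^2|\nabla\Theta|^2)^{1/2}$. It is minimal exactly when
$$\mathcal Q\Theta:=\operatorname{div}(\rho^2\nabla\Theta/W)=0.\tag{2.1}$$
In that case rotation gives the positive Jacobi field $J=\rho/W$, so the graph is stable. Equation (2.1) is invariant under dilations of $\mathbb B$ and isometries of the $x$-space.

### 2.1. The operator on barriers

For $w=w(\theta,u,t)$, set
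$$P=|\nabla w|^2=4uw_u^2+w_\theta^2/u+4\kappa tw_t^2,\qquad \mathcal Mw=|\nabla w|\operatorname{div}(\nabla w/|\nabla w|).$$
Since $\mathcal Mw=\Delta w-\langle\nabla w,\nabla P\rangle/(2P)$,
$$\mathcal Mw=4uw_{uu}+4w_u+\frac{w_{\theta\theta}}u+4\kappa tw_{tt}+2(1+\kappa)w_t-\frac{4uw_uP_u+w_\theta P_\theta/u+4\kappa tw_tP_t}{2P}.\tag{2.2}$$
If $w_\theta<0$ and $\{w=0\}$ is the graph of $\Theta$, then $\mathcal Q\Theta$ has the sign of $\mathcal Mw$.

For $H=H(\theta,u)$, write
$$z=H/u,\qquad \mathbf j=(p,q,a,b,c)=u^{-1}(H_s,H_\theta,H_{ss},H_{s\theta},H_{\theta\theta}).$$
Take $w=u-t-H$ in (2.2). On $\{w=0\}$, the quantity $\mathcal G[H]:=P\mathcal Mw/(8u)$ equals
$$-(1-p)^2\Big(p+\kappa+\frac c2\Big)+\kappa(1-z)\Big(1-2a-\frac c2\Big)+\frac{q^2}4(2-\kappa-p-2a)-(1-p)qb.\tag{2.3}$$
Thus $\mathcal G[H]=LH/u+\mathcal N$, where
$$LH=-(1-2\kappa)H_s-\kappa H-2\kappa H_{ss}-\tfrac{1+\kappa}2H_{\theta\theta},$$
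$$\mathcal N=(2p-p^2)(p+\tfrac c2)-\kappa p^2+\kappa z(2a+\tfrac c2)+\tfrac{q^2}4(2-\kappa-p-2a)-(1-p)qb.$$
In particular, with an absolute constant $C$,
$$|\mathcal N|\le C(|\mathbf j|^2+\kappa^2z^2)\quad\text{when }|\mathbf j|\le1.\tag{2.4}$$

We have $L(e^{\pm\varepsilon\theta}u^{-\sigma})=\Lambda(\sigma,\varepsilon)e^{\pm\varepsilon\theta}u^{-\sigma}$, where
$$\Lambda(\sigma,\varepsilon)=(1-2\kappa)\sigma-\kappa-2\kappa\sigma^2-\tfrac{1+\kappa}2\varepsilon^2.$$
Let $\sigma(\varepsilon)$ be the smaller root of $\Lambda(\cdot,\varepsilon)$.

### 2.2. Existence between barriers

We use two facts about Killing graphs, from Dajczer–Hinojosa–de Lira and Dajczer–de Lira–Ripoll [DHL, DLR]. Let $B=B_r(X)$ with $r\le\rho(X)/2$, so that the Killing cylinder over $\partial B$ is mean convex.

* **(D)** Equation (2.1) is solvable in $B$ for all continuous boundary data.
* **(G)** Every solution in $B$ satisfies $W(X)\le C(k,r/\rho(X),\operatorname{osc}_B\Theta)$.

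Call an upper semicontinuous function $\varphi$, with values in $[-\infty,\infty)$, a *subsolution* if, for every local solution $f$, the function $\varphi-f$ is constant near each of its finite local maxima. Define supersolutions symmetrically. Both satisfy the comparison principle with solutions on balls.

By the strong maximum principle, smooth functions with $\mathcal Q\varphi\ge0$ are subsolutions. So is any upper semicontinuous function that is touched from below by a local subsolution at each point where it is finite.

**Proposition 2.1.** *Let $\Omega=\mathbb B$ or $\Omega=\{t<u\}$. Let $\Theta^+(u,t)$ be a smooth supersolution on $\Omega$, nonincreasing in $t$. In the second case assume $\Theta^+\to-\infty$ at $\partial\Omega$. Suppose some locally bounded subsolution lies below $\Theta^+$.*

*Then there is a smooth solution $\Theta\le\Theta^+$ that dominates every subsolution lying below $\Theta^+$. It depends only on $(u,t)$ and is nonincreasing in $t$.*

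*Proof.* Cover $\Omega$ by countably many balls as above, with closures in $\Omega$, and list each infinitely often. Starting from $\Theta^+$, successively replace the function in each ball by the solution given by (D). This produces a decreasing sequence of continuous supersolutions. By comparison, each dominates every subsolution below $\Theta^+$. By (G) and elliptic regularity, the limit $\Theta$ is a smooth solution. Being maximal, it is $O(k+1)$-invariant.

Let $X^*$ be the reflection of $X$ in $\{x_1=\lambda\}$, where $\lambda>0$, and extend $\Theta$ by $-\infty$ outside $\Omega$. Set $\varphi(X)=\max(\Theta(X),\Theta(X^*))$ for $x_1\le\lambda$, and $\varphi=\Theta$ elsewhere. This is a subsolution below $\Theta^+$, so $\varphi=\Theta$. The monotonicity follows. ∎

### 2.3. Regularity at the axis

**Lemma 2.2.** *Let $\varpi>0$ be smooth on an open set $U\subset\mathbb R^d$. Suppose $\operatorname{div}(\varpi\rho^2\nabla\Theta/W)=0$ on $(0,\rho_0)\times U$, with $\Theta$ and $W$ bounded. Then the even extension of $\Theta$ in $\rho$ is smooth. Its interior $C^l$ bounds depend only on the domain and on bounds for $\Theta$, $W$ and the derivatives of $\log\varpi$.*

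*Proof.* Write $\rho=|\xi|$ with $\xi\in\mathbb R^3$. The equation becomes $\operatorname{div}(\varpi\nabla\Theta/W)=0$ away from $\{\xi=0\}$. Since $|\nabla\Theta|\le C/|\xi|$, the function $\Theta$ is a $W^{1,2}_{\rm loc}$ weak solution across this set. By De Giorgi's theorem it is $C^\nu$ for some $\nu\in(0,\frac12)$.

Interior estimates at scale $\rho$ now give $\rho|\nabla\Theta|+\rho^2|\nabla^2\Theta|\le C\rho^\nu$. Hence $1/W$ is Hölder continuous, and Schauder theory makes $\nabla\Theta$ Hölder continuous. Since $W$ is a smooth function of $(\xi,\nabla\Theta)$, bootstrapping gives smoothness. Finally, restrict $\Theta$ to a line through $0\in\mathbb R^3$. ∎

## 3. Proofs of Theorems A and C

Taking products with $\mathbb R^{n-7}$, and enlarging $V$, reduces both theorems to $n=7$. So let $k=5$. Then $\sigma(\varepsilon)=\frac14(3-\sqrt{1-24\varepsilon^2})$.

Let $O=\{t<u\}\subset\mathbb B$, an open convex cone. For a small $\eta>0$, consider
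$$h=\sum_jm_je^{\varepsilon_j\theta}u^{-\sigma(\varepsilon_j)},\qquad \zeta=h/u,$$
where $0<\varepsilon_j\le\eta$, $m_j>0$ and $\sum m_j<\infty$. Then $Lh=0$. The function $\zeta$ increases from $0$ to $\infty$ in $\theta$, and decreases from $\infty$ to $0$ in $u$.

**Proposition 3.1.** *There are absolute constants $\eta$ and $C_0$ such that (2.1) has a solution on $O$ with*
$$1-t/u\le\zeta(\Theta,u)\le C_0(1-t/u),\tag{3.1}$$
*and with $\Theta_y\le0$ and $X\cdot\nabla\Theta>0$.*

*Proof.* The first and second derivatives of $h$ in $(s,\theta)$, divided by $h$, differ by $O(\eta)$ from those of the model $h=u^{-1/2}$. So for $0<\zeta\le1$ and small $\eta$,
$$\mathcal G[h]=\mathcal N=\zeta^2\big(\tfrac{11}{20}+\tfrac\zeta8+O(\eta)\big)>0.$$
Hence $\zeta(\Theta^-,u)=1-t/u$ defines a smooth subsolution $\Theta^-$ on $O$.

For the supersolution put
$$\gamma=(1+32\zeta^{1/6})^{-1},\qquad Z(\zeta)=\zeta\gamma^2,\qquad H=uZ(\zeta).$$
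The function $Z$ increases from $0$ to $\infty$. We claim that $\mathcal G[H]<0$ wherever $z=Z(\zeta)\le1$. There $z\le z^{1/6}\le\zeta^{1/6}$, which gives
$$\gamma z\le(1-\gamma)/32,\qquad z\le2(1-\gamma).\tag{3.2}$$

First consider the model. The local exponent $\sigma=-H_s/H$ equals $\gamma/2$, and $\sigma_s=\gamma(1-\gamma)/8$. Substituting $p=-\sigma z$ and $a=(\sigma^2-\sigma_s)z$ in (2.3) gives
$$\begin{aligned}5\mathcal G[H]/z&=3\sigma-1-2\sigma^2+2(1-z)\sigma_s+\sigma^2z(11+5\sigma z)\\&\le-(1-\gamma)(1-\tfrac34\gamma)+4\gamma z\le-(1-\gamma)/8.\end{aligned}$$

Now compare a general $h$ with the model at the same value of $\zeta$. The vector $\mathbf j$ is $O(z)$ and changes by $O(\eta z)$. So $\mathcal N$ changes by $O(\eta z^2)$, which is $O(\eta z(1-\gamma))$ by (3.2).

The term $LH/u$ also changes by $O(\eta z(1-\gamma))$. This is immediate if $\gamma\le\frac12$. If $\gamma\ge\frac12$, use $LH=L(H-h)$, and note that $Z(\zeta)-\zeta$ and its first two derivatives in $\log\zeta$ are $O(z(1-\gamma))$. The claim follows for small $\eta$.

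Thus $Z(\zeta(\Theta^+,u))=1-t/u$ defines a supersolution $\Theta^+\ge\Theta^-$. Since $Z(\zeta)/\zeta$ decreases, $\Theta^+$ satisfies the upper bound in (3.1) with $C_0=Z^{-1}(1)$. In particular
$$m_1e^{\varepsilon_1\Theta^+}\le C_0(u-t)u^{\sigma(\varepsilon_1)},$$
so $\Theta^+\to-\infty$ at $\partial O$. Also $\Theta^+$ decreases in $t$. Proposition 2.1 gives $\Theta$, satisfying (3.1) and $\Theta_y\le0$.

For $\lambda\ge1$ we have $\Theta(X/\lambda)\le\Theta^+(X/\lambda)\le\Theta^+(X)$. By maximality, $\Theta(X/\lambda)\le\Theta(X)$. So $X\cdot\nabla\Theta$ is a nonnegative solution of the linearized equation. It is not identically zero, by (3.1), hence it is positive. ∎

### Proof of Theorem A

Choose $\varepsilon_1\le\eta<\frac12$ and $\varepsilon_{j+1}\le\varepsilon_j/2$. Put $p_j=2+2\sigma(\varepsilon_j)\in[3,4]$ and $m_j=\varepsilon_j^{p_j}$. Then
$$\zeta=\sum_j(a_j(\theta)/\rho)^{p_j},\qquad a_j(\theta)=\varepsilon_je^{\varepsilon_j\theta/p_j}.$$
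Let $M$ be the graph given by Proposition 3.1. It is embedded, minimal, stable and diffeomorphic to $O\cong\mathbb R^7$. It is not proper, since it accumulates at the origin.

Since $\rho\Theta_\rho=X\cdot\nabla\Theta-y\Theta_y>0$, we can also write $M$ as $\rho=\mathsf R(\theta,y)$ for $\theta\in\mathbb R$, $y\ge0$. The function $\mathsf R$ is nondecreasing in both variables, and $\mathsf R>y/\sqrt5$.

Let $r(\theta)=\mathsf R(\theta,0)$. By (3.1), $1\le\sum_j(a_j/r)^{p_j}\le C_0$, and therefore
$$C_0^{-1}\sup_ja_j(\theta)\le r(\theta)\le\sum_ja_j(\theta).\tag{3.3}$$

*Completeness.* By (3.3), $r\ge\varepsilon_j/(eC_0)$ on $[-1/\varepsilon_j,-1/(2\varepsilon_j)]$. These intervals have disjoint interiors, so $\int_{-\infty}^0r\,d\theta=\infty$. A divergent path of finite length in $M$ would project to a path converging to a point of $\partial O$. Then $\theta\to-\infty$ along it, and its length would be at least $\int r(\theta)|d\theta|=\infty$. So no such path exists.

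*Volume.* For $\theta\le0$, (3.3) gives $r<1$ and
$$\int_{-1/\varepsilon_N}^0r\,d\theta\le4N+\sum_{j>N}\varepsilon_j/\varepsilon_N\le4N+1.$$
Let $o\in M$ be the point with $\theta=0$ and $x=0$. Given $\theta_0\in[-1/\varepsilon_N,0]$, travel from $o$ along $\{x=0\}$ to $\theta=\theta_0$. Then increase $y$ along a fixed ray, at fixed $\theta$, until $\rho=1$. By monotonicity, these two paths have lengths at most $4N+2$ and $1+\sqrt5$.

On the intrinsic ball of radius $\frac12$ about the endpoint we have $\rho\ge\frac12$, and so $|\theta-\theta_0|\le1$. The balls for $\theta_0=0,-3,-6,\dots$ are therefore disjoint. Each has at least the volume of a Euclidean $7$-ball of radius $\frac12$, by intrinsic monotonicity (see [Fl]). Hence
$$\operatorname{Vol}B^M_{4N+7}(o)\ge c/\varepsilon_N$$
with an absolute $c>0$. Choosing $\varepsilon_N\le c/V(4N+11)$ completes the proof. ∎

### Proof of Theorem C

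Apply Proposition 3.1 to
$$\zeta_\varepsilon=e^{\eta\theta}u^{-1-\sigma(\eta)}+e^{\varepsilon\theta}u^{-1-\sigma(\varepsilon)},\qquad0<\varepsilon\le\eta.$$
Along each ray in $O$, $\Theta$ increases from $-\infty$ to $\infty$. So the hypersurface is a radial graph $|X|=e^{F_\varepsilon}$, with $\partial_\theta F_\varepsilon>0$, over
$$D=\mathbb R_\theta\times(O\cap\{|X|=1\})\cong\mathbb R^7.$$
In the round metric on $D$, the function $F=F_\varepsilon$ solves
$$\operatorname{div}\frac{\nabla F}{\sqrt{1+|\nabla F|^2}}=\frac7{\sqrt{1+|\nabla F|^2}}.$$
For this equation of mean curvature type, interior derivatives are bounded in terms of the oscillation [Si].

We have $-\partial_s\log\zeta_\varepsilon\in[\frac32,2]$ and $|\partial_\theta\log\zeta_\varepsilon|\le\eta$. So (3.1) bounds $F_\varepsilon$ locally, uniformly in $\varepsilon$. It also bounds the oscillation of $F_\varepsilon$ on $\{|\theta-\theta_0|\le1,\ t/u\le\frac34\}$, uniformly in $\theta_0$ and $\varepsilon$. A subsequence therefore converges smoothly, as $\varepsilon\to0$, to a solution $F$. Its graph $M$ satisfies (3.1) with $\zeta_0$, and $|A|\le C/\rho$ where $t/u\le\frac12$.

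By (3.1), $F$ is not independent of $\theta$. So $F_\theta>0$ by the strong maximum principle. Hence $M$ is an angular graph, and is embedded and stable.

Since $u^{-3/2}\le\zeta_0\le C_0(1-t/u)$, the radius $\rho$ is bounded below on $M$ and tends to infinity as $t/u\to1$. A path of finite length thus stays in a compact part of $D$, so $M$ is complete. On $\{x=0\}$, $\rho$ stays bounded as $\theta\to-\infty$, so $M$ is not proper.

Finally, the profile surface of $M$ is stable minimal for the three-dimensional metric $y^5(d\rho^2+\rho^2d\theta^2+dy^2)$. Schoen's estimate [Sc] bounds the curvature of such a surface at a point in terms of its distance to the boundary and the ambient geometry. By scaling, it gives $|A|\le C/\rho$ where $t/u\ge\frac12$. So $|A|$ is bounded. ∎

## 4. Entire solutions in high dimensions

For Theorem B we solve (2.1) on all of $\mathbb B$ and continue the graph through the axis.

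We first fix a small absolute constant $\delta>0$, and then take $k$ large depending on $\delta$. The letter $C$ denotes absolute constants, and $C_\delta$ denotes constants depending only on $\delta$. Neither depends on $k$ or on the sequence
$$0<\varepsilon_1\le1/80,\qquad0<\varepsilon_{j+1}\le\varepsilon_j/2.$$

Put $\sigma_0=\sigma(0)$, $\sigma_1=\sigma(\frac14)$ and $\nu_j=\sigma(\varepsilon_j)-\sigma_0$. For large $k$,
$$0<\sigma_0\le2\kappa,\qquad0<\sigma_1\le\tfrac14,\qquad0<\nu_j\le\varepsilon_j^2.$$
Let $u_0=\delta^{-4}$ and $\alpha=4(1+\sigma_1)\in[4,5]$. Define
$$m=4u_0+\sum_j\big(1-e^{-\varepsilon_j\theta-\nu_js}\big),\qquad g=u^{-\sigma_0}m,\qquad d=e^{-\theta/4}u^{-\sigma_1},$$
$$h=g-d,\qquad E=\frac{\kappa g^2+d^2/\delta}u+u^{-1/2}.$$
Then $Lh=0$, $g_\theta>0$, and $g\to\infty$ as $\theta\to\infty$. We work in the region
$$\mathcal R=\{(\theta,u):u\ge u_0,\ d\le\delta u\}.$$

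In $\mathcal R$ we have $e^{-\theta}\le u^5$, while $5\sum\varepsilon_j\le\frac18$. So the first and second derivatives of $m$ in $(s,\theta)$ are bounded by $u^{1/8}$, and $m\ge4u_0-u^{1/8}$. For large $k$ it follows that, in $\mathcal R$,
$$g\ge-u^{1/8},\qquad g>2u\ \text{ if }u=u_0,\qquad g\le4u_0+\log u\ \text{ if }\theta\le0.\tag{4.1}$$

**Lemma 4.1.** *On $\mathcal R\cap\{g\le3u\}$:*

1. *$E\le C\delta u$, and $|\mathbf j|\le C\delta$ for each of $H=g,\ h+E,\ h-E$;*
2. *$\mathcal G[h+E]>0>\mathcal G[h-E]$;*
3. *$\partial_\theta(h-E)>0$, while $\partial_\theta(h+E)<0$ where $d=\delta u$.*

*Proof.* Assume $\kappa\le\delta$. Then $E/u\le9\kappa+\delta+u^{-3/2}\le C\delta$. The first and second derivatives of $g$, $d$ and $E$ are bounded by $C(\kappa|g|+u^{1/8})$, $Cd$ and $CE$ respectively. This proves (1).

By (2.4), for $H=h\pm E$,
$$|\mathcal N|\le C\,\frac{\kappa^2g^2+u^{1/4}+d^2+E^2}{u^2}\le C(\kappa+u^{-1/4}+\delta)\frac Eu\le C\delta\frac Eu.$$
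For large $k$, the formula for $\Lambda$ gives $L(u^{-1/2})\ge\frac25u^{-1/2}$ and $L(d^2/u)\ge d^2/(2u)$. It also gives
$$L(g^2/u)\ge\Lambda(1+2\sigma_0,0)\frac{g^2}u-C\frac{|g|u^{1/8}+u^{1/4}}u\ge\frac{g^2}{2u}-Cu^{-3/4}.$$
Hence $LE\ge E/3$, and (2) follows for small $\delta$.

For (3), compute
$$\partial_\theta(h\pm E)=g_\theta(1\pm2\kappa g/u)+d/4\mp d^2/(2\delta u),$$
and use $0<g_\theta\le u^{1/8}\le\delta^3u$. ∎

### 4.1. The supersolution

Let $H=h-E$ and $\beta=\alpha-1\in[3,4]$. We bend the hypersurface $t=u-H$ so that it reaches the axis. For $u\ge0$ and $T\ge u_0$ with $T>u$, set
$$\vartheta(u,T)=-\log\big(\delta^4(T-u)T^\beta\big),\qquad \tau(u,T)=T-H(\vartheta(u,T),T).$$
The relation $\theta=\vartheta(u,T)$ is equivalent to
$$u=T(1-v),\qquad v=\Big(\frac{d(\theta,T)}{\delta T}\Big)^4=\delta^{-4}e^{-\theta}T^{-1-\beta}\in(0,1].$$
In particular $(\vartheta,T)\in\mathcal R$.

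Fix $u$. The function $T\mapsto g(\vartheta,T)-2T$ is positive near the left end of its domain and negative for large $T$. This follows from (4.1) and the fact that $g\to\infty$ as $\theta\to\infty$. At a zero its derivative is negative, because $\vartheta_T<0$, $g_\theta>0$ and $|g_T|\le C\delta$. So it has exactly one zero $T_*(u)$.

By Lemma 4.1, $\tau(u,T_*)<0$ and $\tau_T>0$ on $[T_*,\infty)$. Also $\tau\to\infty$ as $T\to\infty$. Thus, for $t\ge0$, the equation $\tau(u,T)=t$ has a unique solution $T(u,t)>T_*$. Define
$$\Theta^+(u,t)=\vartheta(u,T(u,t)).$$
This function is smooth for $u,t\ge0$ and decreasing in $t$.

**Lemma 4.2.** *We have $\mathcal Q\Theta^+<0$ on $\mathbb B$. Moreover,*
$$\Theta^+\ge-\alpha\log(1+t)-C_\delta\ \text{ everywhere},\qquad\Theta^+\le-\alpha\log(1+t)+C_\delta\ \text{ if }u\le t/2.\tag{4.2}$$

*Proof.* Write the graph as $t=f(\theta,u)$, where $f=T-H(\theta,T)$ and $T=T(\theta,u)$ solves $u=T(1-v)$. Then $f_\theta<0$. We must show that
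$$\mathcal P:=u^2\,\mathcal G[u-f]/T^2<0.$$

By (2.3), $u^2\mathcal G[u-f]$ is a polynomial in $\kappa$, $u$, $f$ and the derivatives of $f$ in $(\theta,u)$. In it, $f$ itself occurs only multiplied by $\kappa$. Also $\partial u/\partial T=1+\beta v\ge1$. By the chain rule and scaling, $\mathcal P$ is therefore a smooth function of $(v,\beta,\kappa,z,\mathbf j)$ for all $v\in[0,1]$. Here $z$ and $\mathbf j$ are those of $H$ at $(\theta,T)$, so $|z|\le4$ and $|\mathbf j|\le C\delta$. At $v=0$, $\mathcal P$ equals $\mathcal G[H]<0$.

We compute $\mathcal P$ when $\kappa=0$ and $\mathbf j=0$, where it does not depend on $z$. For $\kappa=0$ and $w=u-U(\theta,t)$, formula (2.2) gives
$$uP\mathcal Mw=2(1-U_t)(4u^2+U_\theta^2)+4U_\theta^2-4uU_{\theta\theta}.$$
In our case $U_t=1+\beta v$ and $U_\theta=-U_{\theta\theta}=Tv$. Replacing $w$ by $f-t$ multiplies $P\mathcal Mw$ by $U_t^{-3}$. Therefore
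$$\mathcal P=-v\,\frac{\beta\,(4(1-v)^2+v^2)-2}{4(1+\beta v)^3}\le-\frac v{1250},$$
because $4(1-v)^2+v^2\ge\frac45$.

The quotient $(\mathcal P-\mathcal P|_{v=0})/v$ is smooth on a compact parameter set. So in general
$$\mathcal P\le\mathcal G[H]+v\big(-\tfrac1{1250}+C\delta\big)<0.$$

For the lower bound in (4.2), we may assume $\Theta^+\le0$. Then (4.1) gives $t\ge T-4u_0-\log T$, so $T\le C_\delta(1+t)$. The bound follows from $\Theta^+\ge-\alpha\log T$.

For the upper bound, note that $t\le(1+C\delta)T\le\frac43T$. If $u\le t/2$, then $T-u\ge T/3$ and $T\ge\max(u_0,\frac34t)$. The bound follows from the formula for $\vartheta$. ∎

### 4.2. The subsolutions

Let
$$\mathcal S=\{(\theta,u,t):(\theta,u)\in\mathcal R,\ 0\le t\le u-h-E\},\qquad \Theta^-(u,t)=\max\{\theta:(\theta,u,t)\in\mathcal S\},$$
with $\max\emptyset=-\infty$. On $\mathcal S$ we have $g\le u+d<2u$, and hence $u>u_0$ by (4.1). The set $\mathcal S$ is closed, and $\theta$ is bounded above on it when $u$ is bounded. So $\Theta^-$ is well defined and upper semicontinuous.

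**Lemma 4.3.** *$\Theta^-$ is a subsolution, and $\Theta^-\le\Theta^+$.*

*Proof.* Suppose $\theta=\Theta^-(u,t)$ is finite. Increasing $\theta$ preserves $\mathcal R$. So maximality forces $t=u-h-E$ and $\partial_\theta(h+E)\ge0$. By Lemma 4.1(3), $(\theta,u)$ is interior to $\mathcal R$.

Near this point, $\mathcal S$ is the smooth region $\{w\ge0\}$ with $w=u-t-h-E$, and $\mathcal Mw>0$ at the point. If a solution $f$ touched $\Theta^-$ from above there, this region would touch $\{\theta\le f\}$ from inside. That would force $\mathcal Mw\le0$. So $\Theta^-$ is a subsolution.

Now let $(\theta,u,t)\in\mathcal S$, and choose $T'>u$ with $\vartheta(u,T')=\theta$. Keep $\theta$ fixed and let $T$ run through $[u,T']$. By Lemma 4.1(1), the inequality $g<2T$ persists, and $T-H(\theta,T)$ increases. Hence $T'>T_*(u)$ and
$$\tau(u,T')\ge u-H(\theta,u)>t.$$
It follows that $T'>T(u,t)$, that is, $\theta<\Theta^+(u,t)$. ∎

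Put $\mu_0=(1+\delta/8)^{-1}$. Given $u\ge u_0$, choose $\theta$ with $d=\delta u/2$. Then $-\alpha\log u\le\theta\le0$. By (4.1),
$$h+E=g+\kappa g^2/u+u^{-1/2}-\delta u/4\le-\delta u/8$$
once $u\ge u_1$, for some $u_1=u_1(\delta)\ge u_0$. Consequently
$$\Theta^-\ge-\alpha\log u\quad\text{on }\Omega_1:=\{u\ge\max(u_1,\mu_0t)\}.\tag{4.3}$$

To cover the rest of $\mathbb B$, fix $\mu=(1+\mu_0)/2$ and take $k$ so large that $(1+\kappa)\mu<1$. For $\lambda\ge1$, the function
$$\ell_\lambda=(u-\mu t)/\lambda-\alpha\log\lambda-K$$
is a subsolution. Indeed, for $w=u-\mu t-\lambda\theta$, formula (2.2) gives $\mathcal Mw\ge2-2(1+\kappa)\mu>0$.

Where $u\le\max(u_1,\mu_0t)$, we have
$$\ell_\lambda\le u_1-(\mu-\mu_0)t/\lambda-\alpha\log\lambda-K\le-\alpha\log(1+t)+C_\delta-K.$$
By (4.2) and (4.3), we can fix $K=K(\delta)$ so that $\ell_\lambda\le\Theta^+$ outside $\Omega_1$ and $\ell_\lambda\le\Theta^-$ on $\partial\Omega_1$. Then the function equal to $\Theta^-$ on $\Omega_1$, and to $\max(\Theta^-,\ell_\lambda)$ elsewhere, is a subsolution below $\Theta^+$. It is bounded on bounded sets.

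### 4.3. The hypersurface and its area

Proposition 2.1 gives a solution $\Theta$ on $\mathbb B$ that is nonincreasing in $t$ and dominates all these subsolutions. Taking $\lambda=1+t$ at each point and using (4.2), we get
$$|\Theta+\alpha\log(1+t)|\le C_\delta\quad\text{where }u\le t/2.\tag{4.4}$$

The function $\Theta$ is bounded on bounded sets, and so is $W$, by (G). By Lemma 2.2, $\Theta$ extends smoothly and evenly to $\rho\in\mathbb R$. The map
$$\mathbb R\times\mathbb R^{k+1}\ni(\rho,x)\longmapsto(\rho e^{i\Theta(\rho,x)},x)$$
is an injective minimal immersion that preserves the distance to the origin. Its image $M$ is therefore properly embedded, and each $M\cap B_R(0)$ is a disk.

At $\theta=1/\varepsilon_N$ and $u\ge u_0$ we have $d\le1$ and $0<g\le4u_0+N+1+\log u$. Take $u=u_2+4N$, with $u_2=u_2(\delta)$ large. Then $g\le u/2$ and $u-h-E\ge1$, so
$$\Theta(u_2+4N,t)\ge1/\varepsilon_N\quad\text{for }t\le1.$$
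On the other hand, $\Theta(1,t)\le\Theta^+(1,t)\le4\log(1/\delta)$. Integrate $W\ge\rho|\Theta_\rho|$ over $|x|\le1$ and $1\le\rho^2\le u_2+4N$. This gives
$$\operatorname{Area}\big(M\cap B_{\sqrt{u_2+4N+1}}(0)\big)\ge|B_1^{k+1}|\,\big(1/\varepsilon_N-4\log(1/\delta)\big).$$
Choose $\varepsilon_N$ so that the right side is at least $V(\sqrt{u_2+4N+5})$. This proves the growth assertion of Theorem B.

## 5. Stability in Theorem B

The Jacobi field $J=\rho/W$ changes sign on the axis, so stability is no longer automatic. We show that for large $k$ the hypersurface is nearly flat in a thin cone around the axis. Hardy's inequality then compensates for the sign change. Since $\delta$ is now fixed, we treat $C_\delta$ as an absolute constant.

**Lemma 5.1.** *For $t_0>0$ let $Z_r=\{u\le r,\ |t-t_0|\le r\}$. There are absolute constants $C,\nu>0$ such that*
$$\operatorname{osc}_{Z_r}\Theta\le C(r/t_0)^\nu\qquad\text{whenever }C\kappa t_0\le r\le t_0/4.$$

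*Proof.* By (4.4), $\operatorname{osc}_{Z_{t_0/4}}\Theta\le C$.

As in Lemma 2.2, regard $\Theta$ as a smooth solution of $\operatorname{div}(\nabla\Theta/W)=0$ on $\mathbb R^3\times\mathbb R^{k+1}$. Put $\hat\xi=\xi/\sqrt r$ and $\hat t=(t-t_0)/r$. Let $\psi(\hat\xi,\hat t)$ be a fixed smooth function, and let $\epsilon$ and $\kappa t_0/r$ be small. On $Z_r$, the same operator applied to $\epsilon\psi$ equals
$$\frac\epsilon r\Big(\Delta_{\hat\xi}\psi+2\psi_{\hat t}+O(\epsilon^2+\kappa t_0/r)\Big).\tag{5.1}$$

For each of the intervals $I=(0,\frac12)$ and $I=(\frac12,1)$, we construct $\psi_I$ on $\{|\hat\xi|\le1,\ |\hat t|\le1\}$. Solve the heat equation $\Delta\psi_0+2\partial_{\hat t}\psi_0=0$ in the direction of decreasing $\hat t$. Take zero data at $\hat t=1$. As lateral data take a nonzero smooth function of $\hat t$, with values in $[0,1]$ and support in $I$. Then $\psi_0(0,0)>0$.

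Put $\psi_I=\psi_0-\chi(\hat t)$, where $\chi>0$, $\chi'<0$, $\chi(-1)\ge1$ and $\chi(0)<\psi_0(0,0)$. Then:

* $\Delta\psi_I+2\partial_{\hat t}\psi_I>0$, $\psi_I\le1$ and $\psi_I(0,0)>0$;
* $\psi_I\le0$ on the boundary outside $\{|\hat\xi|=1,\ \hat t\in I\}$.

By (5.1), $\epsilon\psi_I$ is a subsolution when $0<\epsilon\le\epsilon_0$ and $r\ge C\kappa t_0$, for absolute $\epsilon_0$ and $C$.

Let $m_-$ and $m_+$ be the minimum and maximum of $\Theta$ on $Z_r$, and let $\epsilon=\min(\epsilon_0,(m_+-m_-)/2)$. Consider the value of $\Theta$ at $|\hat\xi|=1$, $\hat t=\frac12$.

If it is at least $(m_++m_-)/2$, then monotonicity in $t$ and comparison give $\Theta\ge m_-+\epsilon\psi_{(0,1/2)}$ on $Z_r$. Otherwise they give $\Theta\le m_+-\epsilon\psi_{(1/2,1)}$. Since $m_+-m_-\le C$, in both cases the oscillation drops by a fixed factor on $Z_{cr}$, for a fixed $c\in(0,1)$. Iterating proves the lemma. ∎

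**Lemma 5.2.** *Fix $L_0\ge1$ and let $\mathcal C=\{|\rho|\le L_0y/k,\ y>0\}$. As $k\to\infty$,*
$$\sup_{\mathcal C}(W-1)\to0,\qquad\sup_{\mathcal C}\,y^2|A|^2/k^2\to0,$$
*uniformly in the sequence $(\varepsilon_j)$.*

*Proof.* Fix $y_0>0$, and dilate so that $y_0=k$, which means $\kappa t_0=1$. Put $Y=y-k$. By Lemma 5.1, which is invariant under dilation, the oscillation of $\Theta$ on $\{0<\rho<L_0+3,\ |Y|<3\}$ is $O(k^{-\nu})$.

On this set $\Theta$ solves the two-dimensional equation
$$\operatorname{div}(\varpi\rho^2\nabla\Theta/W)=0,\qquad\varpi=(1+Y/k)^k.$$
The weights $\varpi$ converge smoothly to $e^Y$. The profile surface $\{\theta=\Theta(\rho,Y)\}$ is minimal for the metric $\varpi(d\rho^2+\rho^2d\theta^2+dY^2)$. It is stable because it is transverse to the Killing field $\partial_\theta$.

By Schoen's estimate [Sc], its Euclidean second fundamental form is at most $C(L_0)/\rho$ on $\{\rho\le L_0+2,\ |Y|\le2\}$. So the function $\theta$ on this surface has Hessian $O(\rho^{-2})$ and oscillation $o(1)$. By interpolation along geodesics,
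$$1-W^{-2}=\rho^2|\nabla\theta|^2=o(1)\quad\text{on }\{\rho\le L_0+1,\ |Y|\le1\}.$$

Lemma 2.2, with $d=1$, now gives interior $C^3$ bounds for $\Theta$ minus a constant, independent of $k$. Since the oscillation tends to zero, so do the first and second derivatives on $\{|\rho|\le L_0,\ Y=0\}$. Hence the two principal curvatures of the profile surface tend to zero there. The other $k$ principal curvatures of $M$ are at most $1/y$ in absolute value. Undoing the dilation gives $y_0^2|A|^2\le o(k^2)+k$. ∎

**End of the proof of Theorem B.** We show that $Q(f)\ge0$. A point has zero capacity, so we may assume that $f$ vanishes near the origin. Take $k\ge L_0$ so large that $W\le2$ on $\mathcal C$.

Let $\mathcal K\subset\mathcal C$ be any cone in the parameter space $\mathbb R^n$. Hardy's inequality along rays, for the measures $dX$ and $\rho^2dX$, holds with constant $(n-2)^2/4=k^2/4$. On $\mathcal C$ we have $|X|^2\le2y^2$. The gradient on $M$ satisfies $|\nabla\phi|^2\ge W^{-2}|\partial_{|X|}\phi|^2$. So for $\phi$ compactly supported away from the origin,
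$$\int_{\mathcal K}|\nabla\phi|^2\ge\frac{k^2}{64}\int_{\mathcal K}\frac{\phi^2}{y^2},\qquad\int_{\mathcal K}J^2|\nabla\phi|^2\ge\frac{k^2}{64}\int_{\mathcal K}\frac{J^2\phi^2}{y^2},\tag{5.2}$$
where the integrals are taken on $M$.

Choose fixed smooth functions $\chi_1,\chi_2$ of $k|\rho|/(L_0y)$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ on $[0,\frac12]$ and $\chi_1=0$ on $[1,\infty]$. Their gradients are supported in the cone $\mathcal T=\{L_0/2\le k|\rho|/y\le L_0\}$. There
$$|\nabla\chi_1|^2+|\nabla\chi_2|^2\le\frac{C_1k^2}{L_0^2y^2},$$
with $C_1$ absolute. Fix $L_0$ so that $C_1/L_0^2\le1/128$.

By Lemma 5.2 and (5.2), for large $k$,
$$Q(\chi_1f)\ge\frac{k^2}{128}\int_{\mathcal C}\frac{\chi_1^2f^2}{y^2}.$$
The Jacobi field $J$ does not vanish on the support of $\chi_2f$. So by (5.2),
$$Q(\chi_2f)=\int_MJ^2\Big|\nabla\frac{\chi_2f}J\Big|^2\ge\frac{k^2}{64}\int_{\mathcal T}\frac{\chi_2^2f^2}{y^2}.$$
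Combining these estimates,
$$Q(f)=Q(\chi_1f)+Q(\chi_2f)-\int_{\mathcal T}\big(|\nabla\chi_1|^2+|\nabla\chi_2|^2\big)f^2\ge0.$$
Every lower bound imposed on $k$ is independent of $(\varepsilon_j)$, and hence of $V$. ∎
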